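\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[utf8]{inputenc}

\title[Stable ideals and split extensions]{Stable ideals, split extensions and the largest element of the Cuntz semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Min}{Min}

\begin{document}

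\begin{abstract}
We answer three questions of R\o rdam on stable C*-algebras. A split extension of stable C*-algebras need not be stable, the sum of two stable ideals need not be stable, and a separable C*-algebra need not have a greatest stable ideal. The counterexamples are separable and of type I. We also determine, in terms of the Cuntz semigroup, the separable stable C*-algebras all of whose extensions by stable ideals are stable, and we construct a non-stable continuous trace C*-algebra with properly infinite multiplier algebra.
\end{abstract}

\maketitle

\section*{Introduction}

A C*-algebra is stable if it is isomorphic to its tensor product with the compact operators $\K$. Since Hjelmborg and R\o rdam gave an intrinsic description of stability in 1998 (\cite{HR}), its permanence properties have been a testing ground for comparison theory. Among separable C*-algebras, stability passes to ideals, quotients and inductive limits. On the other hand, R\o rdam found a non-stable C*-algebra $A$ for which $M_2(A)$ is stable (\cite{R97}), and, in 2001, a non-stable extension of $\K$ by an algebra of the form $C(Z)\otimes\K$ (\cite{R01}). Both constructions rest on Euler classes of vector bundles. Both phenomena are excluded by the corona factorization property, or CFP (\cite{KN}; see also \cite{OPR}).

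The extension in \cite{R01} left several problems open, which R\o rdam collected in \cite[Section 6]{R04}. {\it Is a split extension of separable stable C*-algebras stable?} {\it Is the sum of two stable ideals in a separable C*-algebra stable?} And, {\it does every separable C*-algebra have a greatest stable ideal?} Ghasemi and Koszmider answered the nonseparable version of the last question negatively in \cite{GK20}; see also their nonseparable extension in \cite{GK18}. The algebra in \cite{GK20} is the limit of an uncountable chain of stable ideals, a mechanism that \cite{HR} rules out for separable algebras. To our knowledge, all three questions have remained open in the separable case. We answer them negatively in Example \ref{ex:split} and Theorem \ref{thm:sum}, with C*-algebras of type I.

We use some of the language of Bosa and Petzka \cite{BP}. They study regularity through the largest element $\infty$ of the Cuntz semigroup, by asking whether an element has to equal $\infty$ once a multiple of it does, or once it does after a small element is added. The second condition is their cancellation of small elements at infinity. Stability of an extension is a statement of the same kind: the complement of every positive contraction has to dominate the largest element of the ideal. Twice this complement always does. For split extensions by a simple ideal, cancellation of small elements at infinity is enough to remove the factor two (Proposition \ref{prop:cancel}). In particular, the simple algebras of \cite{R97} cannot serve as the ideal in a split counterexample, although they fail the CFP.

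We use a different obstruction. Dixmier and Douady \cite{DD} applied a fixed point theorem to show that all sections of a certain field of Hilbert spaces over the weak unit ball of $\ell^2$ have a zero. We carry their idea over to the field of all GNS representations of a unital C*-algebra, and we add up independent copies over an infinite product, as R\o rdam does with line bundles. The result is a representation on the standard Hilbert module over the Hilbert cube, in which a positive element reaches the largest Cuntz class only if it already dominated the unit (Proposition \ref{prop:sections}). Since we start from a representation, the resulting extensions are split.

The method gives complete answers as well as counterexamples. In Theorem \ref{thm:char} we show that all extensions of a separable stable C*-algebra $B$ by separable stable ideals are stable if and only if all split ones are, and that this happens exactly when every $x\ll\infty$ in $\Cu(B)$ is absorbed by the class of a projection. In Theorem \ref{thm:families} we show that stable ideals can be prescribed freely above a fixed stable ideal, subject only to the known permanence under smaller ideals and increasing unions. Finally, R\o rdam proved that a $\sigma$-unital C*-algebra of stable rank one is stable if its multiplier algebra is properly infinite (\cite{R97}). Theorem \ref{thm:mult} shows that this fails for continuous trace C*-algebras.

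The paper is organized as follows. Section \ref{sec:prelim} lists the results that we use. In Section \ref{sec:largest} we express stability of an extension through the largest element. Section \ref{sec:fields} contains the construction over state spaces and the fixed point argument. We treat split extensions in Section \ref{sec:split}, and stable ideals and multiplier algebras in Section \ref{sec:appl}.

\section{Notation and Preliminaries}\label{sec:prelim}

Ideals are closed and two-sided. We write $\tilde A$ for $A$ with a new unit adjoined, $\M(A)$ for the multiplier algebra, and $Q=[0,1]^{\N}$ for the Hilbert cube. An \textbf{extension of $B$ by $J$} is a short exact sequence $0\to J\to A\to B\to 0$, and we call it stable if $A$ is stable.

\subsection{The Cuntz semigroup}
We refer to \cite{APT} for Cuntz subequivalence $\precsim$ and the Cuntz semigroup $\Cu(A)$. The class of $a$ is denoted by $\cl{a}$, and $\ll$ is compact containment. The following facts will be used without comment. One has $a\precsim b$ if and only if each $(a-\epsilon)_+$, with $\epsilon>0$, has the form $r^*br$. If $\|a-b\|<\epsilon$, then $(a-\epsilon)_+\precsim b$. One has $\cl{(a-\epsilon)_+}\ll\cl{a}$. Moreover, $\cl{a+b}\leq\cl{a}+\cl{b}$, with equality if $ab=0$. If $a$ lies in the ideal generated by $b$, then $\cl{a}\leq\sup_n n\cl{b}$. In particular, if $A$ is separable, then $\Cu(A)$ has a \textbf{largest element}, denoted by $\infty$ or $\infty_A$.

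For self-adjoint $x$ and positive $y$,
\begin{equation}\label{eq:pospart}
x\leq y\quad\text{implies}\quad x_+\precsim y,
\end{equation}
because $x_+^3=x_+xx_+\leq x_+yx_+$.

A separable C*-algebra $A$ has an approximate unit $(e_k)$ of positive contractions with $e_{k+1}e_k=e_k$. We call it \textbf{almost idempotent}. If $f\in M_n(A)$ is a positive contraction, then
\begin{equation}\label{eq:tails}
n\cl{1-e_k}\leq\cl{1_n-f}\quad\text{in $\Cu(\tilde A)$, for all large $k$.}
\end{equation}
Indeed, put $g_k=(1-e_k)\otimes 1_n$, so that $g_{k-1}g_k=g_k$. For large $k$ we have $\|g_{k-1}fg_{k-1}\|\leq 1/2$, and then $g_k(1_n-f)g_k\geq g_k^2/2$.

\subsection{Stable C*-algebras}
Ideals and quotients of stable C*-algebras are stable, and a nonzero stable C*-algebra has no unit. If $J$ is stable, then there are isometries $t_k\in\M(J)$ such that
\begin{equation}\label{eq:isom}
\|ct_k\|\to0\quad\text{for all } c\in J.
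\end{equation}
To see this, identify $J$ with $J\otimes\K$ and take $t_k=1\otimes s_k$, where the $s_k$ are isometries on $\ell^2$ with orthogonal ranges.

\begin{theorem}[{\cite[Sections 2 and 4]{HR}}]\label{thm:HR}
Let $A$ be a separable C*-algebra.
\begin{enumerate}[\rm(i)]
\item $A$ is stable if and only if, whenever $a\in A_+$ satisfies $ea=a$ for some positive contraction $e\in A$, there is $x\in A$ with $x^*x=a$ and $ax=0$.
\item If $A$ is the closure of an increasing sequence of stable C*-subalgebras, then $A$ is stable.
\end{enumerate}
\end{theorem}

A $*$-homomorphism $\pi\colon B\to\M(J)$ defines a split extension of $B$ by $J$, namely
$$A(\pi)=\{(\pi(b)+c,\,b)\mid b\in B,\ c\in J\}\subseteq\M(J)\oplus B.$$

\subsection{Hilbert modules and convex sets}
We write $(\xi|\eta)$ for the inner product of a Hilbert $C(X)$-module $E$, and $\K(E)$ and $\LL(E)=\M(\K(E))$ for the compact and the adjointable operators. An element $v$ with $(v|v)=1$ is a \textbf{unit section}. It defines the projection $\theta_v\colon\xi\mapsto v(v|\xi)$ in $\K(E)$. Kasparov's stabilization theorem (\cite{Kas}) states that $E\oplus\ell^2(C(X))\cong\ell^2(C(X))$ for every countably generated $E$. Such a module has a class $[E]\in\Cu(C(X))$ (\cite{CEI}).

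We need two classical results on a nonempty compact convex subset $Y$ of a Hausdorff locally convex space. If $Y$ is metrizable and infinite dimensional, then it is homeomorphic to $Q$ by Keller's theorem (\cite{Kel}). The second result extends Kakutani's fixed point theorem.

\begin{theorem}[\cite{Fan,Gli}]\label{thm:KFG}
Let $\Phi$ assign to each $y\in Y$ a nonempty convex subset $\Phi(y)\subseteq Y$. If $\{(y,z)\mid z\in\Phi(y)\}$ is closed in $Y\times Y$, then $y\in\Phi(y)$ for some $y\in Y$.
\end{theorem}

\section{Stability and the largest element}\label{sec:largest}

In this section we reformulate stability in the language of \cite{BP}. The criteria are variants of those in \cite{HR,KN,OPR}, and we prove them in the form that we need.

\begin{definition}
Let $J$ be an ideal in a C*-algebra $R$. An element $y\in M_n(R)_+$ \textbf{dominates} $J$ if $a\precsim y$ for all $a\in J_+$.
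\end{definition}

If $r^*yr$ approximates $a\in J_+$, then we may replace $r$ by $ra^{1/m}$ for large $m$, whose entries lie in $J$. Hence domination depends only on the image of $y$ in $M_n(\M(J))$. If $J$ is separable and stable, then every class in $\Cu(J)$ has a representative in $J$, so $y$ dominates $J$ exactly when $\infty_J\leq\cl{y}$.

\begin{lemma}\label{lem:corona}
Let $J$ be stable and let $y\in M_n(\M(J))_+$. If $1\precsim y$ holds over $\M(J)/J$, then $y$ dominates $J$.
\end{lemma}

\begin{proof}
There is a column $r$ over $\M(J)$ with $r^*yr=1+c$ and $c\in J$. For $t_k$ as in \eqref{eq:isom}, the element $t_k^*r^*yrt_k=1+t_k^*ct_k$ is invertible when $k$ is large. Thus $a\precsim1\precsim y$ over $\M(J)$ for all $a\in J_+$.
\end{proof}

\begin{lemma}\label{lem:stable}
A separable C*-algebra $A$ is stable if and only if $1-e\in\tilde A$ dominates $A$ for every positive contraction $e\in A$.
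\end{lemma}

\begin{proof}
Necessity follows from Lemma \ref{lem:corona}. Conversely, let $a$ and $e$ be as in Theorem \ref{thm:HR}(i). Since $e\precsim1-e$, there is $r\in\tilde A$ with $(e-1/2)_+=r^*(1-e)r$. Put $x=\sqrt2\,(1-e)^{1/2}ra^{1/2}\in A$. Then $ax=0$ and $x^*x=2a^{1/2}(e-1/2)_+a^{1/2}=a$.
\end{proof}

If the quotient is known to be stable, only the ideal has to be tested.

\begin{proposition}\label{prop:criterion}
Let $J$ be an ideal in a separable C*-algebra $A$ such that $A/J$ is stable. Then $A$ is stable if and only if $1-e$ dominates $J$ for every positive contraction $e\in A$.
\end{proposition}

\begin{proof}
Necessity is contained in Lemma \ref{lem:stable}. For the converse, let $(e_k)$ be an almost idempotent approximate unit of $A$. By Lemma \ref{lem:stable} and \eqref{eq:tails}, it suffices to show that $(a-\epsilon)_+\precsim1-e_k$ for all $a\in A_+$, $\epsilon>0$ and $k\in\N$.

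Lemma \ref{lem:stable}, applied to $A/J$, gives $r\in A$ with $\|a-r^*(1-e_k)r+J\|<\epsilon$. Choose $m>k$ so large that $d=r^*(e_m-e_k)r$ satisfies $\|a-d+J\|<\epsilon$. Then $c=(a-d-\epsilon)_+$ belongs to $J$, and $a-\epsilon\leq d+c$. By assumption, $c\precsim1-e_{m+1}$. The positive elements $e_m-e_k$ and $1-e_{m+1}$ are orthogonal, and their sum is at most $1-e_k$. Using \eqref{eq:pospart}, we get
$$\cl{(a-\epsilon)_+}\leq\cl{d}+\cl{c}\leq\cl{e_m-e_k}+\cl{1-e_{m+1}}\leq\cl{1-e_k}.$$
\end{proof}

The next consequence shows that our counterexamples will fail to be stable by the largest possible margin, as measured by matrix size.

\begin{corollary}\label{cor:M2}
If $A$ is an extension of $B$ by $J$, with $B$ and $J$ separable and stable, then $M_2(A)$ is stable.
\end{corollary}

\begin{proof}
Let $f\in M_2(A)$ be a positive contraction with image $\bar f\in M_2(B)$, and let $(e_k)$ be an almost idempotent approximate unit of $B$. By Lemma \ref{lem:stable} and \eqref{eq:tails}, for large $k$,
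$$\cl{1}\leq\cl{1-e_k}+\cl{e_k}\leq2\cl{1-e_k}\leq\cl{1_2-\bar f}$$
in $\Cu(\tilde B)$. Apply the unital $*$-homomorphism $\tilde B\to\M(J)/J$ defined by the extension. By Lemma \ref{lem:corona}, $\infty_J\leq\cl{1_2-f}$, so $1_2-f$ dominates $M_2(J)$. Now use Proposition \ref{prop:criterion}.
\end{proof}

\section{Hilbert modules over state spaces}\label{sec:fields}

In this section we construct representations in which the largest element is hard to reach.

Let $(D_j)_{j\in\Lambda}$ be a nonempty countable family of separable unital C*-algebras. Equip each state space $S(D_j)$ with the weak* topology, and put
$$X=\prod_{j\in\Lambda}S(D_j).$$
This is a metrizable compact convex set, whose points we write as $\omega=(\omega_j)$. For norm continuous functions $\xi,\eta\in C(X,D_j)$, define
$$(\xi|\eta)(\omega)=\omega_j\big(\xi(\omega)^*\eta(\omega)\big).$$
This function is continuous, because the pairing $S(D_j)\times D_j\to\mathbb{C}$ is jointly continuous. Separation and completion turn $C(X,D_j)$ into a Hilbert $C(X)$-module $E_j$. It is generated by the constant functions, hence countably generated, and its fibre at $\omega$ is the GNS space of $\omega_j$.

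Left multiplication gives a unital $*$-homomorphism $\pi_j\colon D_j\to\LL(E_j)$. The constant function $1$ gives a unit section $v_j\in E_j$. As $\|\pi_j(d)v_j\|=\|d\|$, the map $\pi_j$ is injective.

\begin{definition}
We call $E=\bigoplus_{j\in\Lambda}E_j$ the \textbf{state module} of the family $(D_j)$.
\end{definition}

\begin{lemma}\label{lem:trivial}
If $\Lambda'\subseteq\Lambda$ is infinite, then $\bigoplus_{j\in\Lambda'}E_j\cong\ell^2(C(X))$. If $\Lambda$ is infinite and $D_j\neq\mathbb{C}$ for all $j$, then $\K(E)\cong C(Q)\otimes\K$.
\end{lemma}

\begin{proof}
The submodule $v_jC(X)\cong C(X)$ is an orthogonal summand of $E_j$. So $\bigoplus_{j\in\Lambda'}E_j$ is countably generated and has $\ell^2(C(X))$ as an orthogonal summand, and Kasparov's theorem applies. In the second statement $X$ is infinite dimensional, hence homeomorphic to $Q$.
\end{proof}

For a positive element $d$ in a unital C*-algebra $D$, let
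$$\Min(d)=\{\phi\in S(D)\mid\phi(d)=\min\sigma(d)\}.$$
This set is nonempty and convex. The function $d\mapsto\min\sigma(d)$ is norm continuous on $D_+$, so the set of pairs $(d,\phi)$ with $\phi\in\Min(d)$ is closed in $D_+\times S(D)$.

\begin{proposition}\label{prop:sections}
Let $y_j\in(D_j)_+$ be a bounded family, and put $y=\bigoplus_j\pi_j(y_j)\in\LL(E)$. Then the following statements are equivalent.
\begin{enumerate}[\rm(i)]
\item There is $\xi\in E$ such that $(\xi|y\xi)$ has no zero on $X$.
\item For some $j\in\Lambda$, one has $1\precsim y_j$ in $D_j$.
\end{enumerate}
Both hold if $y$ dominates $\K(E)$.
\end{proposition}

\begin{proof}
If $r^*y_jr=1$, then $\xi=\pi_j(r)v_j$ satisfies (i).

Conversely, assume (i). Since $X$ is compact, the condition on $\xi$ is open. We may thus assume that $\xi$ is given by functions $\xi_j\in C(X,D_j)$, almost all of them zero. Put
$$d_j(\omega)=\xi_j(\omega)^*y_j\,\xi_j(\omega),\qquad\Phi(\omega)=\prod_{j\in\Lambda}\Min(d_j(\omega))\subseteq X.$$
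The sets $\Phi(\omega)$ are nonempty and convex, and $\Phi$ has closed graph. By Theorem \ref{thm:KFG}, there is $\omega\in X$ with $\omega\in\Phi(\omega)$. At this point,
$$0<(\xi|y\xi)(\omega)=\sum_j\omega_j(d_j(\omega))=\sum_j\min\sigma(d_j(\omega)).$$
Hence some $d_j(\omega)$ is invertible, and $1\precsim d_j(\omega)\precsim y_j$.

Finally, suppose that $y$ dominates $\K(E)$, and let $v\in E$ be a unit section. There is $r\in\K(E)$ with $\|\theta_v-r^*yr\|<1$. Then $\xi=rv$ satisfies $\|1-(\xi|y\xi)\|<1$, which gives (i).
\end{proof}

The same argument with one more parameter distinguishes unit sections up to homotopy. It is needed only for Theorem \ref{thm:mult}.

\begin{proposition}\label{prop:path}
Let $s$ be a non-unitary isometry in a unital C*-algebra $D$, and put $Y=[0,1]\times S(D)$. Let $b\colon Y\to D$ be continuous, with $b(0,\omega)=1$ and $b(1,\omega)=s$ for all $\omega$. Then $\omega\big(b(t,\omega)^*b(t,\omega)\big)=0$ for some $(t,\omega)\in Y$.
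\end{proposition}

\begin{proof}
Suppose not. Put $d=b^*b$ and consider the closed set
$$Z=\{(t,\omega)\in Y\mid\omega\in\Min(d(t,\omega))\}.$$
At each point of $Z$ the element $d$ is invertible. Therefore $1-bd^{-1}b^*$ is a continuous projection-valued function on $Z$. Let $Z_0$ and $Z_1$ be the subsets of $Z$ on which its norm is $0$ and $1$, respectively. They are closed and disjoint, their union is $Z$, and $\{i\}\times S(D)\subseteq Z_i$ for $i=0,1$.

Choose a continuous $f\colon Y\to[0,1]$ with $f=1$ on $Z_0$ and $f=0$ on $Z_1$. Theorem \ref{thm:KFG} applies to
$$\Phi(t,\omega)=\{f(t,\omega)\}\times\Min(d(t,\omega)).$$
A fixed point $(t,\omega)$ lies in $Z$, say in $Z_i$. Then $t=f(t,\omega)=1-i$, so the point also lies in $Z_{1-i}$. This is a contradiction.
\end{proof}

\section{Split extensions}\label{sec:split}

We first decide which quotients force an extension to be stable. Afterwards we turn to conditions on the ideal.

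\begin{theorem}\label{thm:char}
Let $B$ be a nonzero separable stable C*-algebra. Then the following statements are equivalent.
\begin{enumerate}[\rm(i)]
\item Every extension of $B$ by a separable stable C*-algebra is stable.
\item Every split extension of $B$ by $C(Q)\otimes\K$ is stable.
\item $1\precsim1-b$ in $\tilde B$ for every positive contraction $b\in B$.
\item For every $x\ll\infty$ in $\Cu(B)$ there is a projection $q\in B$ with $x+\cl{q}=\cl{q}$.
\end{enumerate}
If they hold, then $B$ contains an infinite projection.
\end{theorem}

\begin{proof}
Clearly (i) implies (ii).

Assume (ii). Let $E$ be the state module of the constant sequence $D_j=\tilde B$, $j\in\N$, and define $\pi\colon B\to\LL(E)$ by $\pi(b)=\bigoplus_j\pi_j(b)$. By Lemma \ref{lem:trivial}, $A(\pi)$ is a split extension of $B$ by $\K(E)\cong C(Q)\otimes\K$, so it is stable. Let $b\in B$ be a positive contraction. Lemma \ref{lem:stable}, applied to $e=(\pi(b),b)$, shows that $1-\pi(b)=\bigoplus_j\pi_j(1-b)$ dominates $\K(E)$. Proposition \ref{prop:sections} now gives (iii).

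Assume (iii), and let $A$ be an extension of $B$ by a separable stable $J$. For a positive contraction $e\in A$, the relation $1\precsim1-e$ holds in $\tilde B$, and hence in $\M(J)/J$. Thus (i) follows from Lemma \ref{lem:corona} and Proposition \ref{prop:criterion}.

It remains to compare (iii) and (iv). Let $(e_k)$ be an almost idempotent approximate unit of $B$. Then $\cl{e_k}\ll\cl{e_{k+1}}$, and $\sup_k\cl{e_k}=\infty$ because $B$ is stable.

Assume (iii). For each $m$, choose $r_m\in\tilde B$ with $r_m^*(1-e_{m+1})r_m=1$. Then $s_m=(1-e_{m+1})^{1/2}r_m$ is an isometry with $e_ms_m=0$. After multiplying it by a scalar of modulus one, we have $s_m-1\in B$. The projection $p_m=1-s_ms_m^*$ lies in $B$ and satisfies $p_me_m=e_m$. Hence $(1-p_m)b\to0$ for all $b\in B$.

Given $x\ll\infty$, fix $k$ with $x\leq\cl{e_k}\leq\cl{p_k}$ and $p_k\neq0$. The row $w=(s_kp_m,\ p_k)$ satisfies $w^*w=p_m\oplus p_k$, and
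$$(1-p_m)w=\big((1-p_m)(s_k-1)p_m,\ (1-p_m)p_k\big)$$
tends to zero as $m\to\infty$. For large $m$, the projection $q=p_m$ therefore satisfies $\|w^*w-w^*qw\|<1$, whence $q\oplus p_k\precsim q$. This proves (iv), and shows that $q$ is infinite.

Finally, assume (iv). Fix $k$, and choose a projection $q\in B$ with $\cl{e_k}+\cl{q}=\cl{q}$. By Lemma \ref{lem:stable}, $q=r^*(1-e_{k+1})r$ for some $r$. Replacing $q$ by the equivalent projection $(1-e_{k+1})^{1/2}rr^*(1-e_{k+1})^{1/2}$, we may assume that $qe_k=0$. Then $1-e_k-q$ is positive and orthogonal to $q$, so
$$\cl{1-e_k}=\cl{1-e_k-q}+\cl{q}=\cl{1-e_k}+\cl{e_k}\geq\cl{1}.$$
Together with \eqref{eq:tails}, this gives (iii).
\end{proof}

This answers R\o rdam's first question.

\begin{example}\label{ex:split}
{\it There is a split exact sequence
$$0\longrightarrow C(Q)\otimes\K\longrightarrow A\longrightarrow\K\longrightarrow0$$
in which the separable type I C*-algebra $A$ is not stable.}

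Indeed, $\K$ has no infinite projection. Explicitly, $A=A(\pi)$, where $E$ is the state module of infinitely many copies of $\tilde\K$ and $\pi=\bigoplus_j\pi_j$.

The obstruction can be read off from the Cuntz semigroup of the ideal. Let $p\in\K$ be a projection of rank one, and put $z_j=[\pi_j(1-p)E_j]$. Since $1\precsim(1-p)\oplus(1-p)$ over $\tilde\K$, we have $\cl{1}\leq2z_j$ for every $j$. On the other hand, $\cl{1}\nleq\sum_jz_j$ by Proposition \ref{prop:sections}. Thus $2\sum_{j\geq k}z_j=\infty$ for all $k$, while $\sum_jz_j\neq\infty$. This is the pattern through which Bosa and Petzka detect the failure of the CFP in \cite[Sections 4 and 5]{BP}.
\end{example}

\begin{remark}
An infinite projection in a simple C*-algebra is properly infinite (\cite{Cun}), so its class is $\infty$. For simple $B$, the conditions of Theorem \ref{thm:char} therefore hold exactly when $B$ contains an infinite projection. In general even pure infiniteness is not sufficient, since $C_0(\mathbb{R})\otimes\mathcal{O}_2\otimes\K$ has no nonzero projection.
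\end{remark}

Following \cite[Section 4]{BP}, we say that $\Cu(J)$ has \textbf{cancellation of small elements at infinity} if $x+y=\infty$, $x\ll\infty$ and $y\neq0$ together imply $y=\infty$.

\begin{proposition}\label{prop:cancel}
Let $J$ be a nonzero simple separable stable C*-algebra such that $\Cu(J)$ has cancellation of small elements at infinity. Then every split extension of a separable stable C*-algebra by $J$ is stable.
\end{proposition}

\begin{proof}
Write $A=J+B$, where $B\subseteq A$ is a stable C*-subalgebra with $B\cap J=0$. If $BJ=0$, then $A=J\oplus B$ is stable. Otherwise, by simplicity, the ideal generated by $B$ contains $J$.

Let $e\in A$ be a positive contraction. Write $e=b+c$, where $b\in B$ is a positive contraction and $c\in J$ is self-adjoint. Put $b'=\min(2b,1)\in B$ and $c'=(c-1/2)_+\in J$. Then $1-b'=2(1/2-b)_+$ and $1/2-b\leq(1-e)+c'$. By \eqref{eq:pospart},
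$$1-b'\precsim(1-e)+c'.$$
Lemma \ref{lem:stable} gives $\infty_B\leq\cl{1-b'}$. Hence $1-b'$ dominates the ideal generated by $B$, and so $(1-e)+c'$ dominates $J$.

Let $h\in J$ be strictly positive, and put $g=(1-e)^{1/2}h(1-e)^{1/2}$. For $r\in J$, the element $(1-e)^{1/2}rr^*(1-e)^{1/2}$ lies in $\overline{gJg}$, so $r^*((1-e)+c')r\precsim g\oplus c'$. Every element of $J_+$ is a limit of elements $r^*((1-e)+c')r$. It follows that
$$\cl{c'}+\cl{g}=\infty\quad\text{in }\Cu(J),\qquad\text{where }\cl{c'}\ll\infty.$$
If $g=0$, then $e$ acts as a unit on $J$. The image of $A$ in $\M(J)/J$ is then a nonzero unital quotient of $B$, which is impossible. Thus $g\neq0$, and cancellation gives $\infty_J=\cl{g}\leq\cl{1-e}$. We conclude by Proposition \ref{prop:criterion}.
\end{proof}

\begin{remark}\label{rem:sr1}
The cancellation hypothesis holds if $J$ has stable rank one. In that case $z+x\ll y+x$ implies $z\leq y$ (\cite[Theorem 4.3]{RW}; see \cite[Section 2]{APRT}). So if $x+y=\infty$ and $x\ll\infty$, then every $z\ll\infty$ satisfies $z\leq y$. Proposition \ref{prop:cancel} thus applies to the stabilizations of the simple algebras of stable rank one in \cite{R97}, which do not have the CFP.
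\end{remark}

\section{Applications to stable ideals and multiplier algebras}\label{sec:appl}

We now let the algebras $D_j$ vary over quotients of $B$. Given an extension $A$ of $B$ and an ideal $I\subseteq B$, we denote by $A_I$ the preimage of $I$ in $A$.

Call $B$ \textbf{finite in all quotients} if, for every ideal $L\subseteq B$, each isometry in the unitization of $B/L$ is unitary. Examples are the C*-algebras of stable rank one and the algebras $C_0(Y)\otimes\K$. Note that if every isometry in a unital C*-algebra is unitary, then $1\precsim d$ forces $d$ to be invertible: if $r^*dr=1$, then $d^{1/2}r$ is unitary.

\begin{proposition}\label{prop:test}
Let $B$ be separable, stable and finite in all quotients, and let $a\in B_+$ with $\|a\|\geq1$. Then there is a $*$-homomorphism $\pi\colon B\to\M(C(Q)\otimes\K)$ such that, for every ideal $I\subseteq B$,
$$A(\pi)_I\text{ is stable}\iff\|a+I\|\geq1.$$
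\end{proposition}

\begin{proof}
Identify an ideal $L$ with the seminorm $b\mapsto\|b+L\|$, and give the set of ideals the topology of pointwise convergence. As $B$ is separable, this space is second countable. Let $\mathcal{Y}$ be the set of ideals $L$ with $\|a+L\|\geq1$. It contains $0$ and does not contain $B$. Choose a dense sequence $(L_j)$ in $\mathcal{Y}$ in which every term occurs infinitely often.

Let $D_j$ be the unitization of $B/L_j$, let $E$ be the state module of $(D_j)$, and put
$$\pi(b)=\bigoplus_j\pi_j(b+L_j)\in\LL(E).$$
By Lemma \ref{lem:trivial}, $J=\K(E)$ is isomorphic to $C(Q)\otimes\K$.

Suppose first that $\|a+I\|\geq1$, that is, $I\in\mathcal{Y}$. Let $e=(\pi(b)+c,b)$ be a positive contraction in $A(\pi)_I$, where $b\in I$ and $c\in J$. Since $\|b+I\|=0$, the set
$$\Lambda'=\{j\mid\|b+L_j\|<1/2\}$$
is nonempty, and hence infinite. Lemma \ref{lem:trivial} provides an isometry $s\in\LL(E)$ with range $\bigoplus_{j\in\Lambda'}E_j$. Then $s^*(1-\pi(b))s\geq1/2$, so $1\precsim1-e$ in $\M(J)/J$. By Lemma \ref{lem:corona}, $1-e$ dominates $J$. As $I$ is stable, Proposition \ref{prop:criterion} shows that $A(\pi)_I$ is stable.

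Suppose now that $\gamma=\|a+I\|<1$. Choose a continuous $f\colon[0,\infty)\to[0,1]$ with $f=0$ on $[0,\gamma]$ and $f=1$ on $[1,\infty)$. Then $b=f(a)$ is a positive contraction in $I$, and $\|b+L_j\|=1$ for all $j$. The element $y_j=1-(b+L_j)$ is thus not invertible in $D_j$, and by finiteness $1\precsim y_j$ fails for every $j$. By Proposition \ref{prop:sections}, $1-\pi(b)$ does not dominate $J$. Hence $A(\pi)_I$ is not stable, by Lemma \ref{lem:stable}.
\end{proof}

We can now answer the remaining two questions of R\o rdam.

\begin{theorem}\label{thm:sum}
There is a non-stable separable type I C*-algebra $A$ with stable ideals $I_1$ and $I_2$ such that $A=I_1+I_2$. In particular, $A$ has no greatest stable ideal.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:test} to $B=\K\oplus\K$ and $a=(p,p)$, where $p$ is a projection of rank one. The algebra $A=A(\pi)$ is an extension of separable type I algebras. It is not stable, since $\|a+B\|=0$. The ideals $I_1=A_{\K\oplus0}$ and $I_2=A_{0\oplus\K}$ are stable, since $a$ has norm one in both corresponding quotients of $B$, and their sum is $A$. A greatest stable ideal would contain both of them, and so would equal $A$.
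\end{proof}

\begin{remark}
The sum of two stable ideals $I_1,I_2$ is an extension of $I_2/(I_1\cap I_2)$ by $I_1$. In the separable case, $M_2(I_1+I_2)$ is therefore always stable, by Corollary \ref{cor:M2}.
\end{remark}

\begin{example}
Take $B=C([0,1])\otimes\K$ and $a=1\otimes p$ in Proposition \ref{prop:test}. Then $A(\pi)_I$ is stable for every proper ideal $I$, but not for $I=B$. We obtain a separable type I C*-algebra with continuum many maximal stable ideals, one for each point of $[0,1]$.
\end{example}

More generally, stable ideals can be prescribed.

\begin{theorem}\label{thm:families}
Let $B$ be separable, stable and finite in all quotients, and let $\F$ be a set of ideals of $B$. Then the following statements are equivalent.
\begin{enumerate}[\rm(i)]
\item There is an extension $A$ of $B$ by a separable stable C*-algebra $J$ such that $\F=\{I\mid A_I\text{ is stable}\}$.
\item $\F$ contains $0$, every ideal contained in a member of $\F$, and the closure of the union of every increasing sequence in $\F$.
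\end{enumerate}
In {\rm(i)}, the extension can be chosen to be split, with $J$ a direct sum of at most countably many copies of $C(Q)\otimes\K$.
\end{theorem}

\begin{proof}
That (i) implies (ii) follows from Theorem \ref{thm:HR}(ii) and the fact that stability passes to ideals.

Assume (ii). If $B\in\F$, take $J=0$. Otherwise, let $(a_n)$ be a dense sequence in $B_+$, let $I_n$ be the ideal generated by $(a_n-1)_+$, and put $N=\{n\mid I_n\notin\F\}$. We claim that
\begin{equation}\label{eq:family}
I\in\F\iff\|a_n+I\|\geq1\text{ for all }n\in N.
\end{equation}
If $\|a_n+I\|<1$ for some $n\in N$, then $I_n\subseteq I$, so $I\notin\F$. Conversely, let $I\notin\F$, and let $h\in I$ be strictly positive. The ideals generated by $(h-1/k)_+$ increase and have dense union in $I$, so one of them is not in $\F$. After rescaling $h$, we may assume that the ideal generated by $(h-2)_+$ is not in $\F$. Choose $n$ with $\|a_n-h\|<1$. Then $\|a_n+I\|<1$. Moreover $\|h+I_n\|<2$, so $(h-2)_+\in I_n$ and $n\in N$. This proves \eqref{eq:family}.

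For $n\in N$ we have $I_n\neq0$, hence $\|a_n\|>1$. Let $\rho_n\colon B\to\M(J_n)$, with $J_n=C(Q)\otimes\K$, be given by Proposition \ref{prop:test} for $a_n$. Put $J=\bigoplus_{n\in N}J_n$, $\rho=(\rho_n)_n\colon B\to\M(J)$ and $A=A(\rho)$.

Each $A(\rho_n)_I$ is a quotient of $A_I$, so it is stable if $A_I$ is. Conversely, suppose that all the $A(\rho_n)_I$ are stable, and let $e\in A_I$ be a positive contraction. By Lemma \ref{lem:stable}, $1-e$ dominates each $J_n$. Since the $J_n$ are orthogonal ideals, it dominates their finite sums, and hence $J$. So $A_I$ is stable by Proposition \ref{prop:criterion}. The result now follows from Proposition \ref{prop:test} and \eqref{eq:family}.
\end{proof}

Our last application concerns the multiplier algebra. For a stable C*-algebra $A\neq0$, the algebra $\M(A)$ contains every separable unital C*-algebra unitally. No single such containment implies stability, even when $A$ has continuous trace and no unital quotients.

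\begin{theorem}\label{thm:mult}
Let $D$ be a separable unital C*-algebra. There is a separable continuous trace C*-algebra $A$ with spectrum $Q$ such that:
\begin{enumerate}[\rm(i)]
\item $D\otimes\mathcal{O}_2$ embeds unitally into $\M(A)$, so $\M(A)$ is properly infinite;
\item $A$ has no nonzero unital quotient, and $M_n(A)\cong A$ for all $n$;
\item $A$ is not stable.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $E$ be the state module of the single algebra $D_1=D\otimes\mathcal{O}_2$, over $X=S(D_1)\cong Q$, and put $A=\K(E)$. As $E$ has the unit section $v=v_1$, the algebra $A$ is Morita equivalent to $C(X)$. The map $\pi_1$ gives (i). The copy of $\mathcal{O}_2$ gives $E\cong E^n$ for all $n$, and it forces the fibres of $E$ to be infinite dimensional. So $M_n(A)\cong A$, and the image of $A$ under every irreducible representation is isomorphic to $\K$. This proves (ii).

Suppose that $A$ is stable. Let $s\in D_1$ be a non-unitary isometry, and put $v'=\pi_1(s)v$. Take isometries $t_k\in\LL(E)$ as in \eqref{eq:isom}. Using $c=\theta_v$ and $c=\theta_{v'}$, we see that $(v|t_kv)\to0$ and $(v'|t_kv)\to0$. Approximating the unit section $t_kv$ for large $k$, we find $\eta\in C(X,D_1)$ such that
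$$(\eta|\eta)>1/2,\qquad|(v|\eta)|<1/2,\qquad|(v'|\eta)|<1/2$$
everywhere on $X$. For $u\in\{v,v'\}$ and $\alpha,\beta\geq0$ with $\alpha+\beta=1$, it follows that
$$(\alpha u+\beta\eta\,|\,\alpha u+\beta\eta)\geq\alpha^2-\alpha\beta+\beta^2/2>0.$$
Let $t\mapsto b(t,\omega)$ run linearly from $1$ to $\eta(\omega)$ on $[0,1/2]$, and from $\eta(\omega)$ to $s$ on $[1/2,1]$. Then $\omega\big(b(t,\omega)^*b(t,\omega)\big)>0$ for all $(t,\omega)$, contradicting Proposition \ref{prop:path}.
\end{proof}

Theorem \ref{thm:char} settles the role of the quotient in the extension problem. For the ideal we have only sufficient conditions, namely the CFP and Proposition \ref{prop:cancel}. We close with some questions that our arguments leave open.

\begin{question}\leavevmode
\begin{itemize}
\item Is there a non-stable split extension of $\K$ by a simple, separable, nuclear, stable C*-algebra? By Remark \ref{rem:sr1}, the ideal cannot have stable rank one.
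\item Which property of $\Cu(J)$ is equivalent to the stability of all split extensions of separable stable C*-algebras by a given separable stable $J$?
\item If a separable C*-algebra is generated by its stable ideals, is some matrix algebra over it stable?
\end{itemize}
\end{question}

\end{document}
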